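\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[round]{natbib}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newtheorem{remark}{Remark}

\newcommand{\Odd}{\mathrm{Odd}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\lp}{\mathrm{lp}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\zin}{z^{\mathrm{in}}}
\newcommand{\zout}{z^{\mathrm{out}}}
\newcommand{\pos}[1]{\left(#1\right)_{+}}

\title{A $3/2$-Approximation for the Prize-Collecting\\ Traveling Salesman Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the metric prize-collecting traveling salesman problem (PCTSP), a tour through a root may skip clients by paying their penalties, and the objective is the tour length plus the penalties paid.
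The best known approximation ratio is $1.55576$, and it has been open whether the ratio $3/2$ of the Christofides--Serdyukov heuristic for the TSP can be matched.
We give a deterministic $O(|V|^3)$-time $3/2$-approximation algorithm.
Its guarantee holds against the natural linear programming relaxation, which the algorithm never solves.
The algorithm runs two primal-dual growths that use up the penalties at different speeds.
The first builds a tree.
The second groups the clients outside the tree into pieces and labels each piece with the time at which it stops growing.
Parity is then corrected by a join that is rewarded for passing through a piece and pays the label for each repeated pass.
Adapting the two-speed analysis of Zhao, Liu, and Xiao for the multiple-depot TSP, we show that the additional dual value of the first growth pays for these label terms.
\end{abstract}

\section{Introduction}\label{sec:intro}
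The metric traveling salesman problem (TSP) asks for a shortest tour through all points of a finite metric space.
In many routing tasks, however, a client need not be served at any price.
A carrier may, for instance, decline a remote order or hand it to a subcontractor.

The metric prize-collecting TSP (PCTSP), which goes back to \citet{Balas}, models this choice.
Its input is a complete graph $G=(V,E)$ with a metric cost function $c:E\to\mathbb{R}_{\geq0}$, a root $r\in V$, and a penalty $\pi(v)\geq0$ for each client $v\in V\setminus\{r\}$.
We seek a tour through $r$ that minimizes its length plus the penalties of the clients it misses.
Large penalties turn the PCTSP into the TSP, so the problem is APX-hard~\citep{PY}.
All problems discussed below are metric.

For the TSP, \citet{Christofides} and \citet{Serdyukov} obtained the ratio $3/2$ by adding a matching on the odd-degree vertices of a spanning tree.
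\citet{Wolsey} showed that this guarantee also holds against the subtour linear program (LP).
\citet{KKO} later lowered the ratio by a very small constant.

For the PCTSP, \citet{BGSW} gave a $5/2$-approximation by LP rounding, and \citet{GW} gave a primal-dual $2$-approximation.
\citet{ABHK} were the first to go below $2$, and \citet{Goemans} reached $1.915$ by combining the two earlier algorithms.
Using decompositions of LP solutions into trees, \citet{BN} obtained $1.774$, and \citet{BKN} obtained $1.599$.
Most recently, \citet{LiA} sharpened the latter approach to $1.55576$.
\citet{BKN} explicitly left open whether the PCTSP admits a $3/2$-approximation.

\subsection{Our Results}
We answer this question with a deterministic $O(|V|^3)$-time $3/2$-approximation algorithm.
The guarantee is relative to the natural LP relaxation, whose integrality gap is therefore at most $3/2$.
By a reduction of \citet{LiB}, we also obtain a $(3/2+\varepsilon)$-approximation for the path version of the problem, improving on $1.55576+\varepsilon$.

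Our starting point is the algorithm of \citet{ZLX} for the multiple-depot TSP.
They correct parity with half of an optimal solution and some retained forest edges, which leaves extra terms that depend on vertex labels.
They control these terms jointly with the forest cost by growing the root component at a second speed.
The resulting dual value counts the optimal tours that cross the boundary of this component.
We follow the same plan, except that our two speeds govern how fast penalties are used up.

An \emph{outer} growth, which may spend $3/4$ of each penalty, builds a tree $T$.
If $T$ contains a client that the optimum skips, then this client's spending is counted twice, once for the tree and once for the retained edges.
This costs at most $3/2$ times its penalty.
If $T$ misses a client that the optimum visits, then we pay its whole penalty, and the dual solution accounts for only $3/4$ of it.
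The main task is to recover the missing quarter.

We recover it during parity correction.
An \emph{inner} growth, which may spend $1/2$ of each penalty, partitions the clients outside $T$ into pieces.
Each piece $P$ is labeled with the time $\ell(P)$ at which it stops growing.
We compute a join under costs reduced by the inner dual solution.
Half of an optimal solution is cheaper under these costs by the required quarter.
The reduction is justified only for one pass through each piece, so every further pass through $P$ pays $\ell(P)$.
The outer growth spends at least $\ell(P)/2$ on sets that contain $P$, and the dual value of these sets counts how often the optimum reaches $P$.
This pays for the label terms.

Several other ingredients are known.
The growth and its pruning are due to \citet{GW}, and scaling the penalties beforehand appears in \citet{ABHK} and \citet{AhmadiA}.
Letting components grow longer than necessary is central to the Steiner forest algorithms of \citet{AhmadiB} and \citet{GT}.
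Lemma~\ref{lem:piece} extends to many endpoints the primal-dual analysis for paths of \citet{CGRT}.
Splitting off vertices of an LP solution, and combining that solution with tree edges chosen by a threshold, follow \citet{BN} and \citet{BKN}.

\section{Preliminaries}\label{sec:prelim}
We set $\pi(r)=0$.
For a function $g$ on vertices or edges, $g(S)$ is its sum over $S$, with multiplicities.
For a graph $K$, we abbreviate $c(E(K))$ to $c(K)$ and $\pi(V(K))$ to $\pi(K)$.
The edges with exactly one end in $S$ form the cut $\delta(S)$.
The symbol $\uplus$ denotes multiset union, and $\pos{a}=\max\{a,0\}$.

A \emph{tour} is a closed walk through $r$, possibly consisting of $r$ alone.
A connected multigraph that contains $r$ and has only even degrees can be traversed as a tour.
Shortcutting repeated vertices does not make this tour longer.

\begin{definition}[The PCTSP]
Given $(G,c,r,\pi)$, find a tour $C$ minimizing $\cost(C)=c(C)+\pi(V\setminus V(C))$. We denote the minimum by $\opt$.
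\end{definition}

We write $\Odd(K)$ for the vertices of odd degree in $K$.
For a vertex set $O$ of even size, an \emph{$O$-join} is a set of edges whose odd-degree vertices are exactly those of $O$.
In a metric, no $O$-join is cheaper than a minimum-cost perfect matching on $O$, even if edges may be repeated.
With nonnegative weights, a minimum-weight $O$-join in an $n$-vertex graph can be found in $O(n^3)$ time~\citep[Chapter~29]{Schrijver}.
We use two further classical results.

\begin{fact}[\citealp{EJ}]\label{fact:join}
Let $f$ be a nonnegative vector on the edges of a multigraph such that $f(\delta(U))\geq1$ whenever $|U\cap O|$ is odd.
Then $f$ is componentwise at least a convex combination of incidence vectors of $O$-joins.
\end{fact}

\begin{fact}[\citealp{Lovasz}]\label{fact:split}
Let $v$ be a vertex of a loopless multigraph in which all degrees are even.
The edges at $v$ can be paired so that replacing each pair $uv,vu'$ by an edge $uu'$ preserves the local edge-connectivity between any two vertices other than $v$.
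\end{fact}

\section{A Primal-Dual Algorithm for the PCTSP}\label{sec:algorithm}
The algorithm builds a tree $T$ through $r$ and completes it to a tour in two ways.
The first completion is the usual matching.
The second passes through pieces outside $T$ and collects clients there.
Algorithm~\ref{alg} gives the outline, and the next two subsections define its steps.

\begin{algorithm}[t]
\small
\caption{A $3/2$-approximation algorithm for the PCTSP}\label{alg}
\textbf{Input:} An instance $(G,c,r,\pi)$.\\
\textbf{Output:} A tour.
\begin{algorithmic}[1]
\State Run the outer growth and prune it to obtain a tree $T$ (Section~\ref{sec:growth}).
\State Run the inner growth to obtain the pieces and their labels (Section~\ref{sec:growth}).
\State Find a minimum-cost perfect matching $M$ on $\Odd(T)$, and shortcut $E(T)\uplus M$ to a tour $C_1$.
\State Find a minimum-weight admissible join and derive the multiset $J$ of links (Section~\ref{sec:properties}).
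\For{each piece $P$ that contains an end of $J$}
\State Compute the tree $K_P$ and the edge set $Q_P\subseteq E(K_P)$ (Section~\ref{sec:properties}).
\EndFor
\State Shortcut $E(T)\uplus J\uplus\biguplus_P\bigl(E(K_P)\uplus(E(K_P)\setminus Q_P)\bigr)$ to a tour $C_2$.\label{line:second}
\State \Return the one of $C_1,C_2$ with smaller $\cost$.
\end{algorithmic}
\end{algorithm}

We measure the result against the relaxation
\begin{equation}\label{eq:lp}
\lp=\min\Bigl\{c^{\top}x+\sum_{v\in V}\pi(v)(1-y_v)\ \Bigm|\
\begin{array}{l}
x(\delta(S))\geq2y_v\quad\forall\, v\in S\subseteq V\setminus\{r\},\\
x\geq0,\quad 0\leq y\leq1,\quad y_r=1
\end{array}\Bigr\}.
\end{equation}
The edge multiplicities and visited vertices of a tour give a feasible solution, so $\lp\leq\opt$.
Our dual variables are numbers $z_X\geq0$ for sets $X\subseteq V\setminus\{r\}$.
The \emph{load} of an edge $e$ is $\sum_{X:e\in\delta(X)}z_X$.
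We call $z$ \emph{feasible} if no load exceeds the cost of its edge, and we call $e$ \emph{tight} if its load equals $c(e)$.

\begin{remark}
The relaxation of \citet{BKN} also has degree constraints.
These can only increase the optimal value, so our guarantee applies to that relaxation as well.
\end{remark}

\subsection{The Two-Speed Primal-Dual Construction}\label{sec:growth}
\emph{The growth.}
The following procedure takes a set $U\subseteq V$, which need not contain $r$, and a budget for each vertex of $U$.
It starts at time $0$ with $z=0$ and the forest $F=(U,\emptyset)$.
A component of $F$ that does not contain $r$ is \emph{active} if one of its vertices has budget left, and \emph{dead} otherwise.
The component containing $r$ is neither.

Each active component $X$ raises $z_X$ at rate $1/2$.
It also \emph{charges} one of its vertices with budget left, reducing that budget at rate $1$.
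Whenever a tight edge inside $U$ joins two distinct components, it is added to $F$, regardless of their status.
Simultaneous additions are made one at a time, and the components \emph{at time $s$} are those present after all additions at that time.
The growth ends when no component is active, and its state is constant from then on.

Only the total remaining budget of a component affects the process.
We may therefore choose the charged vertices freely in the analysis, and we change them only finitely often.
Loads inside a component never increase, so $z$ stays feasible on the edges inside $U$ and all edges of $F$ stay tight.
The components arising over time form a laminar family, and each induces a subtree of $F$.
A \emph{dead set} is a set that is a dead component at some time.
Each of its vertices has been charged its whole budget by that time.

\emph{Pruning.}
Take a tree of the final forest and a nonempty set $R$ of its vertices.
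While some dead set misses $R$ and has exactly one edge of the current tree in its cut, delete its vertices from the tree.
The result $K$ is a tree containing $R$, and we say that it is \emph{pruned for $R$}.
Let $K(s)$ arise from $K$ by contracting its intersection with each component at time $s$.
These intersections are subtrees, so $K(s)$ is a tree.
We identify its nodes with the components that meet $K$.

\begin{lemma}\label{lem:prune}
Let $K$ be pruned for $R$.
\begin{enumerate}
\item[(i)] Every dead node of $K(s)$ that misses $R$ has degree at least two.
\item[(ii)] At time $s$, every active node of $K(s)$ charges a vertex of $K$.
\item[(iii)] Every $Y\subseteq E(K)$ satisfies $c(Y)=\frac12\int_0^\infty\sum_{X\text{ active at time }s}|Y\cap\delta(X)|\,ds$.
\end{enumerate}
\end{lemma}
\begin{proof}
A node that misses $R$ is not the only node of $K(s)$.
If it were dead and had degree one, pruning would have deleted it. This proves (i).

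For (ii), let $X$ be an active node and $v\in X\setminus V(K)$.
Then $v$ lies in a deleted dead set $X'$, which is disjoint from $K$.
Since $X$ meets $K$, laminarity gives $X'\subsetneq X$.
Thus $X'$ was dead before time $s$, and $v$ has no budget left.

Statement (iii) holds because the edges of $Y$ are tight.
\end{proof}

\emph{The outer growth.}
Run the growth on $V$ with budgets $\frac34\pi$, and call its dual solution $\zout$.
Let $T$ be the tree of $r$, pruned for $\{r\}$, and put
\[
W=V(T),\qquad D=V\setminus W.
\]
Every vertex of $D$ lies in a dead set contained in $D$, namely a deleted set or a final component without $r$.
Hence the maximal dead sets contained in $D$ form a partition $\mathcal Z$ of $D$.

\emph{The inner growth.}
For each $Z\in\mathcal Z$ separately, run the growth on $Z$ with budgets $\frac12\pi$.
Let $\zin$ collect the dual variables of all these runs.
Their final components are the \emph{pieces}, and they partition $D$.
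The \emph{label} $\ell(P)$ of a piece $P$ is the first time at which no inner component inside $P$ is active.
No load inside $P$ changes afterwards, so $P$ is a single component from time $\ell(P)$ on.

For $v\in P$, let $t(v)\leq\ell(P)$ be the total time for which the inner component of $v$ is active.
For $v\in W$, let $t(v)=0$.
Define the \emph{reduced cost}
\[
\bar c(e)=c(e)-\sum_{X:e\in\delta(X)}\zin_X .
\]
A \emph{link} is an edge of $G$ that does not lie inside a piece.
Every link $uv$ satisfies
\begin{equation}\label{eq:link}
\bar c(uv)=c(uv)-\tfrac12t(u)-\tfrac12t(v).
\end{equation}

The next lemma relates the two growths.

\begin{lemma}\label{lem:couple}
The following statements hold.
\begin{enumerate}
\item[(i)] $\bar c(e)\geq0$ for every $e\in E$.
\item[(ii)] The charges of the outer growth can be chosen so that, for every piece $P$, the outer components $X$ with $P\subseteq X\subseteq D$ charge at least $\ell(P)/2$ in total to vertices of $P$.
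\end{enumerate}
\end{lemma}
\begin{proof}
Fix $Z\in\mathcal Z$ and the charges of its inner growth.
Let $s_Z$ be the first time at which $Z$ is a dead outer component.
Until then, every outer component that meets $Z$ is a subset of $Z$, and we choose its charges by the following rule.
If it contains an active inner component, it charges the same vertex as one such component.
Otherwise, if it is active, it charges any vertex with budget left.

\emph{Comparing the growths.}
We claim that, at every time $s\leq s_Z$,
\begin{enumerate}
\item[(a)] each inner component is contained in an outer component, and
\item[(b)] each vertex with inner budget left also has outer budget left.
\end{enumerate}
These statements show that the rule is legal and that each active inner component lies in an active outer component.
We use induction over the finitely many times at which a component, its status, or a charged vertex changes.
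Suppose that (a) and (b) hold before time $s$.
The rule then has the following consequence.
\begin{enumerate}
\item[($*$)] As long as the inner component of $v$ has always been active, the outer growth charges $v$ only while the inner growth does.
\end{enumerate}
A vertex with inner budget left has always been in an active inner component.
Its outer budget started larger, so ($*$) gives (b) at time $s$.

Now suppose that the inner growth adds $uv$ at time $s$, and that $u$ and $v$ were in different outer components before $s$.
Whenever an inner component raised the load of $uv$, the outer component containing it did so too.
Hence $uv$ is tight in the outer growth at time $s$, which gives (a).
Until the next change, the components stay fixed and ($*$) preserves (b).
This proves the claim.
In particular, (b) shows that the inner growth on $Z$ has ended by time $s_Z$.

\emph{(i) Reduced costs.}
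For an edge inside one set of $\mathcal Z$, we use the feasibility of that inner growth.
Let $uv$ be any other edge.
If $u\in Z\in\mathcal Z$, the claim shows that the outer components $X$ with $u\in X\subseteq Z$ have total dual value at least $t(u)/2$, and none of them contains $v$.
The same holds with $u$ and $v$ exchanged.
The outer load of $uv$ is thus at least $(t(u)+t(v))/2$.
Since $\zout$ is feasible, \eqref{eq:link} gives $\bar c(uv)\geq0$.

\emph{(ii) Charges after time $\ell(P)$.}
Let $P\subseteq Z$ with $\ell(P)>0$.
Let $B$ be the set of vertices of $P$ whose inner component is active throughout $[0,\ell(P))$.
Choose a vertex $v_0\in P$ that the inner growth charges just before time $\ell(P)$.
Then $v_0\in B$.
Suppose that the inner component of $v_0$ charges $v$ at a time $s<\ell(P)$.
Then $v$ has been in an active component up to time $s$, and it shares a component with $v_0$ afterwards, so $v\in B$.
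The inner growth therefore charges at least $\ell(P)$ to $B$, which gives $\frac12\pi(B)\geq\ell(P)$.

By ($*$), the outer growth charges each $v\in B$ at most $\frac12\pi(v)$ before time $\ell(P)$.
It has charged $\frac34\pi(v)$ by time $s_Z$.
Hence it charges at least $\frac14\pi(B)\geq\ell(P)/2$ to $B$ between times $\ell(P)$ and $s_Z$.
The components making these charges lie in $Z$, and they contain $P$ by (a).
\end{proof}

We fix outer charges as in Lemma~\ref{lem:couple} and write $\sigma(v)$ for the total outer charge to $v$. Then
\begin{equation}\label{eq:sigma}
\sigma(v)\leq\tfrac34\pi(v)\quad(v\in W),\qquad \sigma(v)=\tfrac34\pi(v)\quad(v\in D).
\end{equation}

\subsection{Parity Correction, Properties, and Running Time}\label{sec:properties}
We define an auxiliary multigraph $H$.
Its nodes are the vertices of $W$ and three copies $P^0,P^1,P^2$ of each piece $P$.
An end of a link in $W$ is represented by itself, and an end in $P$ may be represented by any copy of $P$.
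The graph $H$ has one edge for each link $e$ and each choice of representatives for its two ends.
The weight of this edge is $\bar c(e)$ plus a \emph{toll} of $\ell(P)/2$ for each end represented by a copy $P^0$.
In addition, $H$ has an edge $P^1P^2$ of weight zero for each piece.
All weights are nonnegative by Lemma~\ref{lem:couple}.

Let $O$ consist of $\Odd(T)$ and all nodes $P^1$ and $P^2$.
An $O$-join in $H$ is \emph{admissible} if every $P^1$ and every $P^2$ has degree exactly one in it.
For example, $E(T)$ together with all edges $P^1P^2$ is admissible.
Let $\omega$ be the minimum weight of an admissible join.

Let $J$ be the multiset of links used by an admissible join of weight $\omega$.
The vertices of $W$ with odd degree in $J$ are those of $\Odd(T)$.
For each piece $P$, the copies $P^1,P^2$ together receive zero or two ends of links, and $P^0$ receives an even number.
Regard each piece as a single node, and delete from $J$ every connected component that contains no vertex of $W$.
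Let $2m_P$ be the number of ends of the remaining links in $P$, and call $P$ \emph{used} if $m_P\geq1$.
At least $2m_P-2$ of these ends paid a toll, so
\begin{equation}\label{eq:weight}
\bar c(J)+\sum_{P\text{ used}}(m_P-1)\,\ell(P)\leq\omega .
\end{equation}

For a used piece $P$, list these ends with repetitions as $u_1,\dots,u_{2m_P}$.
Let $K_P$ be the inner tree spanning $P$, pruned for $\{u_1,\dots,u_{2m_P}\}$.
An even number of vertices of $P$ have odd degree in $J$.
Let $Q_P$ be the unique subset of $E(K_P)$ whose odd-degree vertices are exactly these.

\emph{An example.}
Take the shortest-path metric of a cycle $r,a,b,v$ with four edges of length $2$, and let $\pi(a)=\pi(b)=100$ and $\pi(v)=2$.
In the outer growth, $\{v\}$ dies at time $3/2$, and the edges $ab$, $bv$, $ra$ are added at times $2$, $5/2$, $4$.
Pruning deletes $v$, so $T$ is the path $r,a,b$.
The only piece is $P=\{v\}$, with $\ell(P)=t(v)=1$.
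The join $\{rP^1,P^2b\}$ has weight $\omega=3$, whereas the direct edge $rb$ has weight $4$.
We obtain $\cost(C_1)=10$ and $\cost(C_2)=8$.
Their average is $c(T)+\pi(D)+\omega=9$.

The next two lemmas show that this expression always bounds the average.

\begin{lemma}\label{lem:piece}
Every used piece $P$ satisfies
\[
c(K_P)-\tfrac12\pi(K_P)+\tfrac12\sum_{i=1}^{2m_P}t(u_i)\leq(m_P-1)\,\ell(P).
\]
\end{lemma}
\begin{proof}
Fix $s<\ell(P)$.
Let $a(s)$ be the number of active nodes of $K_P(s)$, and let $e(s)$ be the number of indices $i$ for which $u_i$ lies in a dead node.
A dead node $X$ contains at least $2-\deg(X)$ of the ends.
Indeed, it contains an end if $\deg(X)=1$, by Lemma~\ref{lem:prune}(i), and it contains all $2m_P\geq2$ ends if $\deg(X)=0$.
Every node of the tree $K_P(s)$ is active or dead, so
\[
\sum_{X\text{ active}}\deg(X)=2a(s)-2+\sum_{X\text{ dead}}\bigl(2-\deg(X)\bigr)\leq2a(s)-2+e(s).
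\]
Lemma~\ref{lem:prune}(ii) gives $\int_0^{\ell(P)}a(s)\,ds\leq\frac12\pi(K_P)$.
By the definition of $t$, we have $\int_0^{\ell(P)}e(s)\,ds=\sum_i(\ell(P)-t(u_i))$.
Lemma~\ref{lem:prune}(iii) now yields
\[
c(K_P)\leq\tfrac12\pi(K_P)-\ell(P)+m_P\,\ell(P)-\tfrac12\sum_it(u_i).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tours}
Algorithm~\ref{alg} runs in $O(|V|^3)$ time and returns a tour $C$ with $\cost(C)\leq c(T)+\pi(D)+\omega$.
\end{lemma}
\begin{proof}
All sums and unions over $P$ range over the used pieces.

\emph{(i) The first tour.}
The multiset $J\uplus\biguplus_PQ_P$ has odd degree exactly at $\Odd(T)$, so it costs at least $c(M)$. Hence
\[
\cost(C_1)\leq c(T)+\pi(D)+c(J)+\sum_Pc(Q_P).
\]

\emph{(ii) The second tour.}
The multigraph in line~\ref{line:second} has even degrees, by the choice of $J$ and $Q_P$.
It is connected, because $K_P$ joins all ends in $P$ and every component of $J$ reaches $W$ when pieces are regarded as nodes.
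It contains $W$ and all trees $K_P$. Hence
\[
\cost(C_2)\leq c(T)+\pi(D)+c(J)+\sum_P\bigl(2c(K_P)-c(Q_P)-\pi(K_P)\bigr).
\]
Averaging the two bounds gives
\[
\cost(C)\leq c(T)+\pi(D)+c(J)+\sum_P\bigl(c(K_P)-\tfrac12\pi(K_P)\bigr).
\]
By \eqref{eq:link}, $c(J)$ equals $\bar c(J)$ plus $t(u)/2$ for every end $u$ of $J$.
Lemma~\ref{lem:piece} and \eqref{eq:weight} therefore prove the cost bound.

\emph{(iii) Running time.}
A growth on $U$ has $O(|U|)$ merges and deaths, and the next one is found by scanning all edges and components.
All growths and prunings thus take $O(|V|^3)$ time in total.
The graph $H$ has at most $3|V|$ nodes, and we need only a lightest edge from each class of parallel edges.
To find a minimum-weight admissible join, add a constant larger than the total weight of $H$ to each edge, once for every end at a node $P^1$ or $P^2$.
Every $O$-join has degree at least one at these nodes, so a minimum-weight $O$-join under the new weights is the required join.
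This computation, the matching $M$, and the remaining steps take $O(|V|^3)$ time.
\end{proof}

\section{The Analysis}\label{sec:analysis}
Fix an optimal solution $(x,y)$ of \eqref{eq:lp}.
The feasible region is a rational polyhedron, so we may take $(x,y)$ to be rational.
We first bound $\omega$ by half of $x$, some retained tree edges, and label terms.
We then use the outer growth to bound the tree, the retained edges, and the label terms.

For $\gamma\in[0,1)$, let $R_\gamma=\{v\in W:y_v>\gamma\}$, which contains $r$.
Let $Y_\gamma$ be a cheapest subset of $E(T)$ that has the same degree parity as $T$ at every vertex of $W\setminus R_\gamma$.
We choose $Y_\gamma$ to depend only on $R_\gamma$.
For each piece $P$, define
\[
\kappa_P=\min\bigl\{\tfrac12x(\delta(X)):P\subseteq X\subseteq D\bigr\}.
\]
Informally, $\kappa_P$ bounds the number of trips that $x$ makes from $W$ to $P$.

\subsection{Bounding $\omega$}
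\begin{lemma}\label{lem:parity}
It holds that
\[
\omega\leq\tfrac12c^{\top}x-\tfrac14\sum_{v\in D}\pi(v)y_v+\int_0^1c(Y_\gamma)\,d\gamma+\tfrac12\sum_P\ell(P)\pos{\kappa_P-1}.
\]
\end{lemma}
\begin{proof}
We extract paths from $x$, route them in $H$, and add the sets $Y_\gamma$ to obtain a fractional admissible join.

\emph{(i) Extracting paths.}
Choose a positive integer $N$ such that every $Nx_e$ is an even integer, and take $Nx_e$ copies of each edge $e$.
In this multigraph, all degrees are even, and the edge-connectivity between $r$ and any other vertex $v$ is at least $2Ny_v$.
Apply Fact~\ref{fact:split} to the vertices of $D$ one after another, discarding loops.
The resulting edges correspond to edge-disjoint walks in the original multigraph.
Each walk joins two distinct vertices of $W$ and has its interior in $D$.

Give each walk mass $1/(2N)$.
Since connectivities to $r$ are preserved, every nonempty $S\subseteq W\setminus\{r\}$ satisfies
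\begin{equation}\label{eq:cross}
\text{the walks with exactly one end in $S$ have total mass at least }\max_{v\in S}y_v .
\end{equation}
If $P\subseteq X\subseteq D$, then a walk that visits $P$ uses at least two edges of $\delta(X)$.
The walks visiting $P$ thus have total mass at most $\kappa_P/2$.

Now regard each piece as a single node and erase all loops and cycles from each walk.
This leaves a path of links with the same two ends that visits each piece at most once.
Let $n_P\leq\kappa_P/2$ be the total mass of the paths through $P$.
As $\bar c\geq0$, the reduced costs of the paths, weighted by their masses, sum to at most $\frac12\bar c^{\top}x$.

The inner growth charges $\frac12\pi(v)$ to each $v\in D$.
Each unit of this charge raises $\zin_X$ by $1/2$ for some set $X$ with $v\in X\subseteq D$, and $x(\delta(X))\geq2y_v$ for such a set.
Therefore
\begin{equation}\label{eq:reduced}
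\tfrac12\bar c^{\top}x=\tfrac12c^{\top}x-\tfrac12\sum_X\zin_X\,x(\delta(X))\leq\tfrac12c^{\top}x-\tfrac14\sum_{v\in D}\pi(v)y_v .
\end{equation}

\emph{(ii) Routing the paths in $H$.}
Put $g_P=\min\{n_P,1\}$.
For each path and each piece $P$ on it, independently choose representatives for its two ends in $P$.
With probability $g_P/n_P$, use $P^1$ and $P^2$ in uniformly random order.
Otherwise, use $P^0$ for both.

Define a vector $f$ on the edges of $H$ as the sum of three parts:
the expected incidence vectors of the routed paths, weighted by their masses;
the value $1-g_P$ on each edge $P^1P^2$;
and the average of the incidence vectors of $Y_\gamma$ over $\gamma\in[0,1)$.
Then $f(\delta(P^1))=f(\delta(P^2))=1$ for every piece.
The expected mass routed through $P^0$ is $n_P-g_P$, and each unit of it pays tolls of $\ell(P)$.
Moreover,
\[
n_P-g_P=\pos{n_P-1}\leq\pos{\kappa_P/2-1}\leq\tfrac12\pos{\kappa_P-1}.
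\]
Together with \eqref{eq:reduced}, this shows that the weight of $f$ is at most the bound in the lemma.

\emph{(iii) The cut condition.}
Let $U$ be a set of nodes of $H$ with $|U\cap O|$ odd.
By taking the complement if necessary, assume that $r\notin U$.

Suppose first that $U$ contains exactly one of $P^1,P^2$ for some piece $P$.
Consider a path routed through this pair, and fix its representatives in all other pieces.
Each of its two links at $P$ crosses $\delta(U)$ under exactly one of the two orders of $P^1,P^2$.
So the two links cross once in total in expectation, and these paths contribute at least $g_P$ to $f(\delta(U))$.
The edge $P^1P^2$ contributes another $1-g_P$.

Suppose now that $U$ separates no such pair, and let $S=U\cap W$.
Then $|S\cap\Odd(T)|$ is odd. Put $\mu=\max_{v\in S}y_v$.
Every routed path with exactly one end in $S$ has a link crossing $\delta(U)$, so the paths contribute at least $\mu$ by \eqref{eq:cross}.
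For $\gamma\geq\mu$, the set $S$ misses $R_\gamma$, and hence
\[
|Y_\gamma\cap\delta(S)|\equiv\sum_{v\in S}\deg_{Y_\gamma}(v)\equiv\sum_{v\in S}\deg_T(v)\equiv1\pmod2 .
\]
The sets $Y_\gamma$ thus contribute at least $1-\mu$.
In both cases, $f(\delta(U))\geq1$.

By Fact~\ref{fact:join}, $f$ is at least a convex combination of $O$-joins.
Each of these joins has degree at least one at every $P^1$ and $P^2$, while $f$ has degree exactly one there.
Every join with a positive coefficient is therefore admissible.
Since weights are nonnegative, one of them weighs no more than $f$.
\end{proof}

\subsection{Bounding the Tree Cost and the Labels}
The retained edges may have to reach vertices that spent little or nothing, so we bound them together with the tree.
A dead component that forces a retained edge has degree at least three in $T$, and this gives a saving in the bound for $T$.

\begin{lemma}\label{lem:tree}
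It holds that $c(T)+\int_0^1c(Y_\gamma)\,d\gamma\leq\sum_{v\in W}\sigma(v)(2-y_v)$.
\end{lemma}
\begin{proof}
Fix $\gamma$ and write $R=R_\gamma$.
Contract $R$ in $T$ to one vertex.
Scan the edges of $T$ in the order in which the outer growth added them, keeping an edge unless it is a loop or closes a cycle with kept edges.
The kept edges form a spanning tree of the contracted graph.
This tree has a subset $Y$ with the same degree parity as $T$ at each vertex of $W\setminus R$, and $c(Y_\gamma)\leq c(Y)$.

Fix a time $s$.
For a node $X$ of $T(s)$, put $d_T(X)=|E(T)\cap\delta(X)|$ and $d_Y(X)=|Y\cap\delta(X)|$.
Let $a(s)$ be the number of active nodes, and let $b(s)$ be the number of active nodes that miss $R$.

\emph{(i) The edges of $T$.}
Besides its active and dead nodes, the tree $T(s)$ has exactly one node, the one containing $r$. Thus
\begin{equation}\label{eq:degT}
\sum_{X\text{ active}}d_T(X)\leq2a(s)-\sum_{X\text{ dead}}\bigl(d_T(X)-2\bigr).
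\end{equation}
Every term of the last sum is nonnegative, by Lemma~\ref{lem:prune}(i) applied to the set $\{r\}$.

\emph{(ii) The edges of $Y$.}
Merge all nodes of $T(s)$ that meet $R$ into one.
The resulting nodes correspond to the components formed by the kept edges that were added by time $s$.
The edges of $Y$ between distinct nodes of $T(s)$ were added later, so they form a forest on the resulting nodes.

Let $\mathcal I$ be the set of dead nodes $X$ that miss $R$ and have $d_Y(X)\geq1$.
The non-isolated nodes of this forest are among the merged node, the $b(s)$ active nodes that miss $R$, and $\mathcal I$.
So the forest has at most $b(s)+|\mathcal I|$ edges, and
\begin{equation}\label{eq:degY}
\sum_{X\text{ active}}d_Y(X)\leq2b(s)+\sum_{X\in\mathcal I}\bigl(2-d_Y(X)\bigr).
\end{equation}
For $X\in\mathcal I$, the choice of $Y$ gives $d_Y(X)\equiv d_T(X)\pmod2$.
Hence $d_Y(X)=1$ implies $d_T(X)\geq3$, and in every case $2-d_Y(X)\leq d_T(X)-2$.

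Adding \eqref{eq:degT} and \eqref{eq:degY} and applying Lemma~\ref{lem:prune}(iii), we get
\[
c(T)+c(Y)\leq\int_0^\infty\bigl(a(s)+b(s)\bigr)\,ds .
\]
By Lemma~\ref{lem:prune}(ii), active nodes charge only vertices of $W$, so those that miss $R$ charge only vertices of $W\setminus R$.
It follows that $c(T)+c(Y_\gamma)\leq\sigma(W)+\sigma(W\setminus R_\gamma)$.
A vertex $v\in W$ lies outside $R_\gamma$ exactly when $\gamma\geq y_v$, so integrating over $\gamma$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:budget}
It holds that $\sum_{v\in V}\sigma(v)y_v+\frac12\sum_P\ell(P)\pos{\kappa_P-1}\leq c^{\top}x$.
\end{lemma}
\begin{proof}
Let $\sigma(v,X)$ be the amount that the outer component $X$ charges to $v$.
Then $\sum_{v\in X}\sigma(v,X)=2\zout_X$, and the feasibility of $\zout$ gives
\[
c^{\top}x\geq\sum_X\zout_X\,x(\delta(X))=\sum_X\sum_{v\in X}\sigma(v,X)\cdot\tfrac12x(\delta(X)).
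\]
In every term with $\sigma(v,X)>0$, we have $\frac12x(\delta(X))\geq y_v$.
If moreover $v\in P\subseteq X\subseteq D$ for a piece $P$, then $y_v\leq1$ gives
\[
\tfrac12x(\delta(X))\geq\max\{y_v,\kappa_P\}\geq y_v+\pos{\kappa_P-1}.
\]
By Lemma~\ref{lem:couple}(ii), the charges $\sigma(v,X)$ of this kind sum to at least $\ell(P)/2$ for each piece.
Pieces are disjoint, so no charge is counted for two of them.
\end{proof}

\subsection{Analyzing the Approximation Ratio}
The label terms of Lemma~\ref{lem:parity} occur with the same coefficient in Lemma~\ref{lem:budget}, so they cancel when we combine the bounds.

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg} is deterministic, runs in $O(|V|^3)$ time, and returns a tour $C$ with
\[
\cost(C)\leq\tfrac32\,\lp\leq\tfrac32\,\opt .
\]
\end{theorem}
\begin{proof}
Lemma~\ref{lem:tours} gives the running time.
By Lemmas~\ref{lem:tours}, \ref{lem:parity}, and~\ref{lem:tree},
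\[
\cost(C)\leq\sum_{v\in W}\sigma(v)(2-y_v)+\pi(D)+\tfrac12c^{\top}x-\tfrac14\sum_{v\in D}\pi(v)y_v+\tfrac12\sum_P\ell(P)\pos{\kappa_P-1}.
\]
By Lemma~\ref{lem:budget}, the last term is at most $c^{\top}x-\sum_{v\in V}\sigma(v)y_v$.
Using \eqref{eq:sigma}, we conclude that
\begin{align*}
\cost(C)&\leq\tfrac32c^{\top}x+\sum_{v\in W}2\sigma(v)(1-y_v)+\sum_{v\in D}\bigl(\pi(v)-\tfrac14\pi(v)y_v-\sigma(v)y_v\bigr)\\
&\leq\tfrac32c^{\top}x+\tfrac32\sum_{v\in W}\pi(v)(1-y_v)+\sum_{v\in D}\pi(v)(1-y_v)\ \leq\ \tfrac32\,\lp .\qedhere
\end{align*}
\end{proof}

The last display explains the outer budget.
The sum over $W$ requires it to be at most $\frac34\pi$, and the sum over $D$ requires it to be at least $\frac34\pi$.

In the \emph{prize-collecting stroll problem}, the tour is replaced by a path between two given vertices.
\citet{LiB} proved that a polynomial-time $\rho$-approximation for the PCTSP yields a polynomial-time $(\rho+\varepsilon)$-approximation for this problem, for every fixed $\varepsilon>0$.
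Theorem~\ref{thm:main} thus has the following consequence.

\begin{corollary}
For every fixed $\varepsilon>0$, the prize-collecting stroll problem has a polynomial-time $(3/2+\varepsilon)$-approximation algorithm.
\end{corollary}

\section{Conclusion}\label{sec:conclusion}
We have shown that the PCTSP can be approximated within $3/2$ in cubic time, and that its natural relaxation has integrality gap at most $3/2$.
These bounds match those of Christofides, Serdyukov, and Wolsey for the TSP.
The improvement comes from letting the parity correction collect penalties, with the cost of repeated passes covered by the longer of two primal-dual growths.
Our argument does not go below $3/2$.
It remains open whether every $\alpha$-approximation for the TSP yields an $(\alpha+\varepsilon)$-approximation for the PCTSP, a second question of \citet{BKN}.

\end{document}
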